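\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newenvironment{roenumerate}{\begin{enumerate}[(i)]}{\end{enumerate}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\dfn}{\textbf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\Qt}{\widetilde{Q}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\OS}{\Omega^\infty\Sigma^\infty}

\begin{document}

\title[Weakly Infinite-Dimensional Compacta]
      {Products of Weakly Infinite-Dimensional Compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

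\begin{abstract}
 We construct a weakly infinite-dimensional compact metric space whose
 square is strongly infinite-dimensional.  We also construct a free
 action of the Cantor group on a strongly infinite-dimensional
 compactum with weakly infinite-dimensional orbit space, and deduce
 that weakly infinite-dimensional compacta need not have property~C.
 The method echoes the fact that phantom maps form a
 square-zero ideal.  Finally, we exhibit an infinite-dimensional
 compactum of stable cohomotopy dimension two.  It is weakly
 infinite-dimensional and has finite cohomological dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns Alexandroff's division of compacta (compact
metrisable spaces) into two classes.  A compactum is weakly
infinite-dimensional if every sequence of pairs of disjoint closed
sets admits partitions with empty intersection.  Otherwise, like the
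Hilbert cube, it is strongly infinite-dimensional.  Two long-standing
questions ask whether the first class is closed under finite products,
and whether it coincides with the class of compacta with property~C;
see \cite[Chapter~6]{en} and \cite{fe}.  We show that both answers are
negative.

Our construction echoes the work of Christensen and Strickland on
phantom maps~\cite{cs}.  A phantom map has to pass infinitely many
tests, one for each map from a finite spectrum.  However, any spectrum
can be assembled from sums of test objects in just two layers, and so
the phantom maps form a square-zero ideal.  Weak
infinite-dimensionality also imposes infinitely many conditions for
each pair of closed sets.  We arrange that all the conditions
belonging to one pair can be met by just two competing sections, so
that the cohomology classes which they destroy form a square-zero
ideal.  Each pair then costs a single sign, and a Borsuk--Ulam theorem
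can deal with all choices of signs at once.

Section~\ref{se:ess} contains the definitions and the Borsuk--Ulam
theorem.  The construction is made in Section~\ref{se:con}, and is
applied to zero-dimensional maps in Section~\ref{se:light} and to
products in Section~\ref{se:prod}.  These sections share the square-zero theme just
described, but no theorem, with~\cite{cs}.  Section~\ref{se:stable}
gives an example of a different kind.  It uses two points
from~\cite{cs}: towers of finite spectra can be regarded as homology
theories, and targets with finite homotopy groups receive no essential
phantom maps.

Here are the results in detail.  The main one is the following.

\begin{thm}\label{th:prod}
 There are weakly infinite-dimensional compacta $X$ and $Y$ such that
 $X\times Y$ is strongly infinite-dimensional.  Consequently, there is
 a weakly infinite-dimensional compactum whose square is strongly
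 infinite-dimensional.
\end{thm}

Without compactness such examples were known.  E.~Pol~\cite{ep} found a
weakly infinite-dimensional space whose product with the irrationals is
strongly infinite-dimensional, and van Mill and R.~Pol~\cite{mp} found
a complete space with property~C whose square is strongly
infinite-dimensional.  Neither phenomenon can occur for compacta.
Indeed, a product of two compacta with property~C has
property~C~\cite{ro}.  Moreover, Hattori and Yamada~\cite{hy} proved
that a compactum is weakly infinite-dimensional if it maps with weakly
infinite-dimensional fibres to a compactum with property~C.  Our next
result shows that their hypothesis on the base cannot be relaxed to
weak infinite-dimensionality, even when the fibres are Cantor sets.

\begin{thm}\label{th:light}
 The group $\prod_{j\ge1}\Z/2$ acts freely on a strongly
 infinite-dimensional compactum in such a way that the orbit space is
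 weakly infinite-dimensional.
\end{thm}

\begin{cor}\label{cor:C}
 There is a weakly infinite-dimensional compactum without property~C.
\end{cor}

Property~C was introduced by Haver~\cite{ha} and by Addis and
Gresham~\cite{ag}.  It lies between countable-dimensionality and weak
infinite-dimensionality.  R.~Pol's weakly infinite-dimensional
compactum which is not countable-dimensional~\cite{rp} has property~C.
An example as in Corollary~\ref{cor:C} was announced in a preprint of
P.~Borst.  We know of no published proof, and we make no use of that
work.

The last result concerns cohomological dimension.  We write $\pi^*_s$
for stable cohomotopy.

\begin{thm}\label{th:stable}
 There is a compactum $Z$ of infinite covering dimension such that
 $\pi_s^n(Z,A)=0$ for all closed $A\subset Z$ and all $n\ge3$.  It is
 weakly infinite-dimensional, and $\dim_\Z Z\le2$.
\end{thm}

Thus stable cohomotopy dimension (see~\cite{no}) differs from covering
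dimension.  Infinite-dimensional compacta of finite integral
cohomological dimension were first constructed by
Dranishnikov~\cite{dr}.  By work of Ancel~\cite{an} they never have
property~C, so Theorem~\ref{th:stable} gives a second proof of
Corollary~\ref{cor:C}.  Our construction of $Z$ follows the method of
Dydak and Walsh~\cite{dw} and Levin~\cite{le}, with a theorem of
McGibbon~\cite{mc} on infinite loop spaces as the additional input.

\section{Essential families}\label{se:ess}

All maps and real functions on spaces are continuous, and $I=[-1,1]$.

\begin{defn}
 A \dfn{pair} in a compactum $X$ consists of two disjoint closed sets
 $A$ and $B$.  A function $g\colon X\ra\R$ \dfn{separates} the pair if
 $g<0$ on $A$ and $g>0$ on $B$.  A family of pairs is
 \dfn{inessential} if its members can be separated by functions with no
 common zero.  We call $X$ \dfn{weakly infinite-dimensional} if every
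 infinite sequence of pairs in $X$ is inessential, and \dfn{strongly
 infinite-dimensional} otherwise.
\end{defn}

The zero sets of separating functions are exactly the partitions
between $A$ and $B$, so this agrees with the usual definition.  A
family is inessential as soon as some subfamily is.  Weak
infinite-dimensionality passes to closed subspaces and to finite
disjoint unions.

\begin{defn}
 A compactum $X$ has \dfn{property~C} if, for any open covers
 $\mathcal U_1,\mathcal U_2,\dotsc$, there are families
 $\mathcal V_k$ of pairwise disjoint open sets such that
 $\mathcal V_k$ refines $\mathcal U_k$ and $\bigcup_k\mathcal V_k$
 covers $X$.
\end{defn}

The following lemma will reduce our problems to finitely many
equations.

\begin{lemma}\label{le:finite}
 Let $Q$ be a compactum with functions $u_k\colon Q\ra I$ for $k\ge1$.
 Let $Z_1\supset Z_2\supset\dotsb$ be closed subsets of $Q$ whose
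 intersection is weakly infinite-dimensional.  Then for some $L$ there
 are functions $g_1,\dots,g_L\colon Q\ra\R$ with no common zero in
 $Z_L$, such that $g_k=u_k$ wherever $u_k=\pm1$.
\end{lemma}

\begin{proof}
 Put $Z=\bigcap_LZ_L$.  Separate the pairs
 $(Z\cap u_k^{-1}(-1),\,Z\cap u_k^{-1}(1))$ by functions $g_k$ on $Z$
 with no common zero.  After multiplying $g_k$ by a large constant and
 truncating, we may assume that it agrees with $u_k$ on
 $Z\cap u_k^{-1}\{\pm1\}$.  Extend it by $u_k$ over
 $u_k^{-1}\{\pm1\}$, and then over $Q$ by Tietze's theorem.  The
 compact sets $Z_L\cap\{g_1=\dots=g_L=0\}$ decrease and have empty
 intersection, so one of them is empty.
\end{proof}

\subsection{A Borsuk--Ulam theorem}

Let $\Gamma=\{\pm1\}^r$ act on $S=S^{d_1}\times\dots\times S^{d_r}$ by
changing signs.  A nontrivial character of $\Gamma$ has the form
$\gamma\mapsto\prod_{i\in T}\gamma_i$ for a nonempty set $T$.  We call
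$\max T$ its \dfn{last index}.

Suppose that we are given subgroups $\Gamma_0,\Gamma_1,\dots,\Gamma_L$
of $\Gamma$.  Put
\[ \Delta=S\times\prod_{k=1}^L I^{\Gamma/\Gamma_k}. \]
We write its points as $(\theta,\xi)$, where
$\xi_k\colon\Gamma/\Gamma_k\ra I$, and we write $1$ for the identity
coset.  The group $\Gamma$ acts on $\Delta$ by
$\gamma(\theta,\xi)=(\gamma\theta,\gamma\xi)$, where
$(\gamma\xi)_k(c)=\xi_k(\gamma c)$.

The next result is a variant of the Borsuk--Ulam theorems for products
of spheres and balls due to Fadell and Husseini~\cite{fh} and
Ramos~\cite{ra}.  The Euler class argument is the standard one.

\begin{prop}\label{pr:bu}
 Suppose that for each $i$ there are at most $d_i$ pairs $(k,\chi)$
 such that $0\le k\le L$ and $\chi$ is a character with last index $i$
 which is nontrivial on $\Gamma_k$.  Let
 $h_0,\dots,h_L\colon\Delta\ra\R$ be functions such that, for $k\ge1$,
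 \[ h_k(\theta,\xi)=\xi_k(1)\qquad\text{whenever }\xi_k(1)=\pm1. \]
 Then there is a point $v\in\Delta$ with the following properties:
 \begin{roenumerate}
  \item $h_k(\gamma v)=0$ for all $\gamma\in\Gamma$ and $1\le k\le L$.
  \item The function $\gamma\mapsto h_0(\gamma v)$ is constant on each
   coset of $\Gamma_0$.
 \end{roenumerate}
\end{prop}

\begin{proof}
 Let $\Gamma$ act on $\R^\Gamma$ by translation, and define equivariant
 maps $F_k\colon\Delta\ra\R^\Gamma$ by $F_k(v)(\gamma)=h_k(\gamma v)$.
 There is a splitting
 \[ \R^\Gamma=\R^{\Gamma/\Gamma_k}\oplus W_k, \]
 in which the first projection averages over cosets, and $W_k$ is the
 sum of the characters that are nontrivial on $\Gamma_k$.  Put
 \[ U=\bigoplus_{k=1}^L\R^{\Gamma/\Gamma_k},\qquad
    W=\bigoplus_{k=0}^LW_k. \]
 The maps $F_1,\dots,F_L$ and the $W_0$-component of $F_0$ together form
 an equivariant map $F\colon\Delta\ra U\oplus W$.  We need to show that
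 $F$ has a zero.

 The representations $U$ and $W$ give vector bundles over $M=S/\Gamma$,
 and
 \[ H^*(M;\F_2)=\F_2[t_1,\dots,t_r]/(t_1^{d_1+1},\dots,t_r^{d_r+1}). \]
 The mod $2$ Euler class $e(W)$ is a product of linear forms
 $\sum_{i\in T}t_i$, one for each character in $W$.  Expand this product
 in the polynomial ring, and order the monomials lexicographically with
 $t_r>\dots>t_1$.  The leading monomial is $\prod t_i^{m_i}$, where
 $m_i$ counts the summands of $W$ with last index $i$.  By hypothesis
 $m_i\le d_i$, so $e(W)\ne0$.

 Now $D=\Delta/\Gamma$ is a disc bundle for $U$.  Its boundary sphere
 bundle $\partial D$ consists of the points where some $\xi_k(c)$ is
 $\pm1$.  At such a point we have $h_k(\gamma v)=\xi_k(c)$ for every
 $\gamma\in c$, so the $(k,c)$ coordinate of the $U$-component of
 $F(v)$ is $\xi_k(c)$.  Hence the linear homotopy from $F$ to the map
 $(\theta,\xi)\mapsto(\xi,0)$ has no zeros over $\partial D$.  Regard
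 both maps as sections of the pullback of $U\oplus W$ to $D$.  They have
 the same relative Euler class in $H^*(D,\partial D;\F_2)$, namely the
 product of the Thom class of $U$ with $e(W)$.  This is nonzero by the
 Thom isomorphism, so $F$ has a zero.
\end{proof}

\section{A square-zero construction}\label{se:con}

We fix some notation for this section and the next two.  Put
\[ n_j=(j+1)4^j,\qquad \Theta=\prod_{j\ge1}S^{n_j},\qquad
   G=\prod_{j\ge1}\{\pm1\}, \]
where $S^{n_j}$ is the unit sphere in $\R^{n_j+1}$.  The group $G$ acts
freely on $\Theta$.  Let $G_L\cong\{\pm1\}^L$ be the subgroup of those
$a$ with $a_j=1$ for $j>L$.

\begin{prop}\label{pr:con}
 Let $P$ be a nonempty compactum.  There exist a compactum $Q$, a map
 $\pi\colon Q\ra P$, closed subsets $X_1\supset X_2\supset\dotsb$ of
 $Q$, and a map $\sigma\colon P\times\Theta\ra Q$ with the following
 properties:
 \begin{roenumerate}
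  \item $X=\bigcap_LX_L$ is weakly infinite-dimensional.
  \item $\pi\sigma(x,\theta)=x$.
  \item For all $x\in P$, $\theta\in\Theta$ and $L\ge1$, there is an
   element $a\in G_L$ with $\sigma(x,a\theta)\in X_L$.
 \end{roenumerate}
\end{prop}

\begin{proof}
 Assign to each integer $i\ge1$ a \dfn{level} $\ell(i)$, with
 $1\le\ell(i)\le i$, so that every positive integer occurs as a level
 infinitely often.  Let $D_i$ be the closed unit ball in
 $\R^{n_{\ell(i)}+1}$, and put
 \[ Q=P\times\prod_{i\ge1}D_i. \]
 We write points of $Q$ as $z=(x,s_1,s_2,\dots)$ and set $\pi(z)=x$.

 Call a function on $Q$ \dfn{$i$-early} if it depends only on
 $x,s_1,\dots,s_{i-1}$.  The functions that are $i$-early for some $i$
 are dense in the separable space $C(Q,\R^d)$, and an $i$-early function
 is also $(i+1)$-early.  We can therefore choose
 \begin{itemize}
  \item $j$-early functions $f_j\colon Q\ra\R$ which form a dense subset
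   of $C(Q,\R)$;
  \item $i$-early functions $w_i\colon Q\ra\R^{n_{\ell(i)}+1}$ such
   that, for each $j$, those with $\ell(i)=j$ form a dense subset of
   $C(Q,\R^{n_j+1})$.
 \end{itemize}
 (In each case, give the members of a countable dense set of early
 functions distinct and sufficiently large indices, and use the zero
 function for any index left over.)  Choose also functions
 $\phi_i\colon\R\ra[0,1]$ with pairwise disjoint supports, such that
 $\phi_i=1$ on a nonempty open interval $J_i\subset(0,1)$.

 For each $i$, consider the following closed condition on $z\in Q$:
 \begin{equation}\tag{$*_i$}
  \text{if }f_{\ell(i)}(z)\in J_i,\text{ then }\|w_i(z)+s_i\|\ge1.
 \end{equation}
 Let $X_L$ be the set of points that satisfy $(*_i)$ for every $i$ with
 $\ell(i)\le L$.

 (i): Let $(A_m,B_m)$, for $m\ge0$, be pairs in $X$.  By density there
 is a $j$ such that $f_j<0$ on $A_0$ and $f_j>1$ on $B_0$.  There is
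 then an $i$ of level $j$ such that, for $1\le m\le n_j+1$, the $m$th
 coordinate of $w_i$ is less than $-1$ on $A_m$ and greater than $1$ on
 $B_m$.  Choose $t\in J_i$.  The function $f_j-t$ separates
 $(A_0,B_0)$.  As $\|s_i\|\le1$, the coordinates of $w_i+s_i$ separate
 the next $n_j+1$ pairs.  By $(*_i)$, these functions have no common
 zero in $X$.

 (ii): Define $\sigma(x,\theta)=(x,s_1,s_2,\dots)$ by the recursion
 \[ s_i=\phi_i\bigl(f_{\ell(i)}(x,s_1,\dots,s_{i-1})\bigr)\,
        \theta_{\ell(i)}. \]
 This makes sense because $f_{\ell(i)}$ is $i$-early.  The map $\sigma$
 is continuous and satisfies (ii).

 (iii): Put $a_j=1$ for $j>L$.  We compute the coordinates
 $s_1,s_2,\dots$ of $\sigma(x,a\theta)$ in order, fixing each of
 $a_1,\dots,a_L$ only when it is first needed.  Suppose that
 $s_1,\dots,s_{i-1}$ have been found, and do not depend on the signs
 that are still free.  Put $j=\ell(i)$.  The values of $w_i$ and $f_j$
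 are now determined.  Moreover, $f_j$ is $j$-early, so the same value of
 $f_j$ is used at every index of level $j$.

 If $j>L$, then $s_i$ is determined and there is nothing to check.  If
 $\phi_i(f_j)=0$, then $s_i=0$ whatever $a_j$ may be, and $(*_i)$ holds
 vacuously.  There remains the case where $j\le L$ and
 $\phi_i(f_j)\ne0$.  Here $\phi_{i'}(f_j)=0$ for all other indices $i'$
 of level $j$, so $a_j$ is still free.  Since
 \[ \|w_i+\theta_j\|+\|w_i-\theta_j\|\ge2, \]
 we can choose $a_j$ with $\|w_i+a_j\theta_j\|\ge1$.  If $f_j\in J_i$,
 then $s_i=a_j\theta_j$, so $(*_i)$ holds.  Any sign that is never
 needed may be taken to be $1$.
\end{proof}

The device of imposing different conditions at different values of one
function is familiar from constructions of hereditarily
infinite-dimensional spaces; see~\cite{rsw}.  What matters here is
part~(iii).

\begin{note}
 Take $L=1$ and fix $\theta$.  Although $X_1$ is cut out by infinitely
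 many conditions, part~(iii) covers $P$ by two closed sets, over each of
 which $X_1\ra P$ has a section.  The kernel of
 $\check H^*(P)\ra\check H^*(X_1)$ is therefore a square-zero ideal.
 This is our analogue of \cite[Theorem~1.2]{cs}.  Below we also use the
 fact that the two sections are interchanged as $\theta_1$ moves to its
 antipode.
\end{note}

\section{Zero-dimensional maps}\label{se:light}

We now choose the base $P$.  For $a\in G$, let $a_{<k}\in G_{k-1}$ be
obtained by replacing $a_j$ with $1$ for all $j\ge k$.  Put
\[ C=\prod_{k\ge1}I^{G_{k-1}},\qquad \Pt=\Theta\times C. \]
The group $G$ acts on $C$ by $(a\xi)_k(c)=\xi_k(a_{<k}c)$, and the
diagonal action on $\Pt$ is free.  Let $P$ be the compactum $\Pt/G$, and
write $[\theta,\xi]$ for the orbit of $(\theta,\xi)$.  In this section
and the next, $Q$, $\pi$, $X_L$, $X$ and $\sigma$ are obtained by
applying Proposition~\ref{pr:con} to this $P$.

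Choose a base point in each sphere.  Let $\Theta_L\subset\Theta$ be the
set where $\theta_j$ is the base point for all $j>L$, and let
$C_L\subset C$ be the set where $\xi_k=0$ for all $k>L$.  Both are
invariant under $G_L$.  For $1\le k\le L$, put
\[ H_k=\{a\in G_L\mid a_{<k}=1\}, \]
so that $G_L/H_k=G_{k-1}$.  A character of $G_L$ is nontrivial on $H_k$
if and only if it involves some $a_j$ with $j\ge k$.

\begin{proof}[Proof of Theorem~\ref{th:light}]
 Form the pullback
 \[ \Qt=\{(z,v)\in Q\times\Pt\mid\pi(z)=[v]\}, \]
 and let $\Xt_L$ and $\Xt$ be the preimages of $X_L$ and $X$.  The group
 $G$ acts freely on $\Xt$ through the second coordinate.  The orbit
 space is $X$, which is weakly infinite-dimensional.

 Suppose that $\Xt$ is weakly infinite-dimensional.  Apply
 Lemma~\ref{le:finite} to the functions $u_k(z,(\theta,\xi))=\xi_k(1)$
 on $\Qt$.  This gives functions $g_1,\dots,g_L$ with no common zero in
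 $\Xt_L$.

 In Proposition~\ref{pr:bu}, take $\Gamma=G_L$, $S=\Theta_L$,
 $\Gamma_0=1$ and $\Gamma_k=H_k$ for $k\ge1$.  Then
 $\Delta=\Theta_L\times C_L\subset\Pt$.  There are $2^{j-1}$ characters
 with last index $j$, and each is nontrivial on $\Gamma_k$ only for
 $1\le k\le j$.  As $j2^{j-1}\le n_j$, the numerical hypothesis holds.
 Put $h_0=0$, and for $k\ge1$ and $v=(\theta,\xi)$ put
 \[ h_k(v)=g_k\bigl(\sigma([v],\theta),v\bigr). \]
 The boundary hypothesis holds because $g_k=u_k$ wherever $u_k=\pm1$.
 Since $[av]=[v]$, we obtain a point $v=(\theta,\xi)$ with
 \[ g_k\bigl(\sigma([v],a\theta),av\bigr)=0
    \qquad\text{for all }a\in G_L\text{ and }1\le k\le L. \]
 By Proposition~\ref{pr:con}(iii), one of the points
 $(\sigma([v],a\theta),av)$ lies in $\Xt_L$.  This is a contradiction.
\end{proof}

Corollary~\ref{cor:C} now follows from the theorem of Hattori and
Yamada.  We include the short argument for the case that we need.

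\begin{proof}[Proof of Corollary~\ref{cor:C}]
 Suppose that $X$ has property~C, and let $(A_k,B_k)$ be a sequence of
 pairs in $\Xt$.  The projection $\rho\colon\Xt\ra X$ is closed and has
 zero-dimensional compact fibres.  Hence, for each $k$, the space $X$
 has a cover $\mathcal U_k$ by open sets $U$ admitting a map
 $\rho^{-1}U\ra\{\pm1\}$ which is $-1$ at points of $A_k$ and $1$ at
 points of $B_k$.  Choose disjoint refinements $\mathcal V_k$ as in
 property~C.  By compactness and normality, there are closed sets
 $E_k\subset\bigcup\mathcal V_k$ which cover $X$.  As the members of
 $\mathcal V_k$ are disjoint, there is a map
 $\rho^{-1}E_k\ra\{\pm1\}$ of the same kind.  By Tietze's theorem it
 extends to a function on $\Xt$ separating $(A_k,B_k)$.  These functions
 have no common zero.  Thus $\Xt$ is weakly infinite-dimensional,
 contrary to what we have just proved.
\end{proof}

\section{The product problem}\label{se:prod}

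We keep the space $X$ of the previous section.  Applying
Proposition~\ref{pr:con} a second time, with $\Theta$ as the base, we
get
\[ \pi'\colon Q'\ra\Theta,\qquad Y=\bigcap_LY_L\subset Q',\qquad
   \sigma'\colon\Theta\times\Theta\ra Q'. \]
Both $X$ and $Y$ are weakly infinite-dimensional.

The function $\xi_k(1)$ used above does not descend to $P$.  However, a
point of $\Theta$ can be used to select a value of $\xi_k$, as follows.

\begin{lemma}\label{le:eval}
 There are functions $e_k\colon P\times\Theta\ra I$ such that
 $e_k([\theta,\xi],\theta)=\xi_k(1)$ for all $(\theta,\xi)\in\Pt$.
\end{lemma}

\begin{proof}
 Put
 \[ e_k([\theta,\xi],y)=\sum_{c\in G_{k-1}}\xi_k(c)
    \prod_{j<k}\frac{1+c_j\langle\theta_j,y_j\rangle}{2}. \]
 Replacing $(\theta,\xi)$ by $(a\theta,a\xi)$ merely reindexes the sum
 by $c\mapsto a_{<k}c$, so $e_k$ is well defined and continuous.  The
 products are nonnegative and sum to $1$, so $e_k$ takes values in $I$.
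 When $y=\theta$, the product is $1$ for $c=1$ and $0$ for all other
 $c$.
\end{proof}

There is one new difficulty.  We need a good sign vector for each
factor, and which vectors are good for $Y$ may depend on the vector
chosen for $X$.  We use the function $h_0$ of Proposition~\ref{pr:bu} to
remove this dependence.

\begin{proof}[Proof of Theorem~\ref{th:prod}]
 Suppose that $X\times Y$ is weakly infinite-dimensional.  Apply
 Lemma~\ref{le:finite} to the functions
 $u_k(z,z')=e_k(\pi(z),\pi'(z'))$ on $Q\times Q'$.  This gives functions
 $g_1,\dots,g_L$ with no common zero in $X_L\times Y_L$.

 In Proposition~\ref{pr:bu}, take
 \[ \Gamma=G_L\times G_L,\quad S=\Theta_L\times\Theta_L,\quad
    \Gamma_0=G_L\times1,\quad \Gamma_k=H_k\times1\ \ (k\ge1). \]
 Write elements of $\Gamma$ as $(a,b)$, and order the coordinates as
 $a_1,b_1,a_2,b_2,\dots,a_L,b_L$.  A character whose last coordinate is
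 $a_j$ or $b_j$ involves only $a_1,b_1,\dots,a_j,b_j$.  There are at
 most $4^j$ such characters, and each can be nontrivial on $\Gamma_k$
 only for $0\le k\le j$.  As $n_j=(j+1)4^j$, the numerical hypothesis
 holds.

 We have $\Gamma/\Gamma_k=G_{k-1}\times G_L$ for $k\ge1$.  A point of
 $\Delta$ can therefore be written as
 \[ v=\bigl(\theta,\theta',(\xi^d)_{d\in G_L}\bigr),
    \qquad\xi^d\in C_L, \]
 and the action is
 \[ (a,b)v=\bigl(a\theta,b\theta',(a\xi^{bd})_{d\in G_L}\bigr). \]
 Define maps $p\colon\Delta\ra Q$ and $q\colon\Delta\ra Q'$ by
 $p(v)=\sigma([\theta,\xi^1],\theta)$ and
 $q(v)=\sigma'(\theta,\theta')$.  Then
 \begin{equation}\label{eq:pq}
  p((a,b)v)=\sigma([\theta,\xi^b],a\theta),\qquad
  q((a,b)v)=\sigma'(a\theta,b\theta').
 \end{equation}
 Choose a metric on $Q'$, and put
 \[ h_0(v)=\dist(q(v),Y_L),\qquad h_k(v)=g_k(p(v),q(v))\ \ (k\ge1). \]
 Lemma~\ref{le:eval} gives $u_k(p(v),q(v))=\xi^1_k(1)$, so the boundary
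 hypothesis holds.  We thus obtain a point $v$ such that
 \begin{enumerate}[(a)]
  \item $\bigl(p((a,b)v),q((a,b)v)\bigr)$ is a common zero of
   $g_1,\dots,g_L$ for all $a$ and $b$;
  \item for each $b$, the number $\dist(q((a,b)v),Y_L)$ is independent
   of $a$.
 \end{enumerate}

 We now use Proposition~\ref{pr:con}(iii) twice.  First choose
 $b\in G_L$ with $\sigma'(\theta,b\theta')\in Y_L$.  By~\eqref{eq:pq}
 and~(b), the point $q((a,b)v)$ lies in $Y_L$ for every $a$.  Then choose
 $a\in G_L$ with $\sigma([\theta,\xi^b],a\theta)\in X_L$.
 By~\eqref{eq:pq} and~(a), the functions $g_1,\dots,g_L$ have a common
 zero in $X_L\times Y_L$.  This contradiction shows that $X\times Y$ is
 strongly infinite-dimensional.

 Finally, $X\amalg Y$ is weakly infinite-dimensional, and its square
 contains $X\times Y$ as a closed subspace.
\end{proof}

\section{Stable cohomotopy dimension}\label{se:stable}

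This section is independent of Sections~\ref{se:con}--\ref{se:prod}.
Any compact metric pair $(Z,A)$ is the inverse limit of a sequence of
compact polyhedral pairs $(M_i,N_i)$.  For a spectrum $E$ we use the
\v Cech groups
\[ E^n(Z,A)=\varinjlim_iE^n(M_i,N_i), \]
and $\pi_s^n$ is the case of the sphere spectrum.  These groups are
continuous under inverse limits, and they have Mayer--Vietoris sequences
for closed subsets.

\begin{prop}\label{pr:stable}
 Let $Z$ be a compactum such that $\pi^n_s(Z)\ra\pi^n_s(A)$ is
 surjective for all $n\ge2$ and all closed $A\subset Z$.
 \begin{roenumerate}
  \item If $E$ is a connective spectrum, then $E^n(Z,A)=0$ for all
   $n\ge3$ and all closed $A$.  In particular, $\dim_\Z Z\le2$.
  \item $Z$ is weakly infinite-dimensional.
 \end{roenumerate}
\end{prop}

We believe that (ii) is known to experts, and we claim no novelty for
it.

\begin{proof}
 (i): Let $n\ge3$.  For closed sets $A$ and $A'$, the hypothesis implies
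 that $\pi_s^{n-1}(A)\ra\pi_s^{n-1}(A\cap A')$ is onto.  Thus a class in
 $\pi^n_s(Z)$ that vanishes on $A$ and on $A'$ also vanishes on
 $A\cup A'$.  Every such class vanishes on a closed neighbourhood of each
 point, so $\pi_s^n(Z)=0$.  The exact sequence of the pair now gives
 $\pi_s^n(Z,A)=0$.

 As in \cite[Section~7]{cs}, we regard the tower of finite spectra
 $\Sigma^\infty M_i/N_i$ as a homology theory.  It is represented by the
 telescope $T$ of their Spanier--Whitehead duals, so that
 $E^n(Z,A)=\pi_{-n}(E\wedge T)$.  We have just shown that $\pi_mT=0$ for
 $m\le-3$.  The same then holds for $E\wedge T$ whenever $E$ is
 connective.

 (ii): Given pairs $(A_k,B_k)$ for $k\ge1$, choose $h_k\colon Z\ra I$
 equal to $-1$ on $A_k$ and to $1$ on $B_k$.  Put $h=(h_1,h_2,h_3)$ and
 $A=h^{-1}(\partial I^3)$, and identify $\partial I^3$ with $S^2$.  The
 stable class of $h|_A$ extends over $Z$.  By the homotopy extension
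 theorem, for some $j\ge1$ there is a based map
 \[ H\colon Z_+\wedge S^j\ra S^2\wedge S^j \]
 with $H(z,t)=h(z)\wedge t$ for $z\in A$.  Here we take
 $S^j=I^j/\partial I^j$.

 Put $h'=(h_4,\dots,h_{j+3})$ and $B=(h,h')^{-1}(\partial I^{j+3})$.  Let
 \[ \kappa\colon\partial(I^3\times I^j)\ra S^2\wedge S^j \]
 be the map that collapses $(I^3\times\partial I^j)\cup(*\times I^j)$.
 This subcomplex is contractible, so $\kappa$ is a homotopy equivalence.
 The map $z\mapsto H(z,h'(z))$ extends $\kappa\circ(h,h')|_B$ over $Z$.
 It follows that $(h,h')|_B$ extends to a map $Z\ra\partial I^{j+3}$.
 The coordinates of this map separate the first $j+3$ pairs and have no
 common zero.
\end{proof}

\subsection{Maps to a Moore space}

Let $V=S^3\cup_2e^4$.  This is a $2$-connected finite complex whose
homotopy groups are finite $2$-groups.  We shall solve stable extension
problems one at a time, while keeping a map to $V$ essential.

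The first ingredient is the well-known unstable form of the fact that
spectra with finite homotopy groups receive no nonzero phantom maps
\cite[Propositions~1.5 and~1.6]{cs}.

\begin{lemma}\label{le:phantom}
 Let $T$ be a CW complex which is the union of finite subcomplexes
 $T_1\subset T_2\subset\dotsb$.  A map $T\ra V$ that is null on every
 $T_r$ is null.
\end{lemma}

\begin{proof}
 By the Milnor sequence, the homotopy classes of such maps are
 parametrised by $\varprojlim^1\pi_1\Map(T_r,V)$, with the constant maps
 as base points.  These groups are finite, so the $\varprojlim^1$ set is
 a point.
\end{proof}

\begin{defn}
 A connected CW complex $K$ is \dfn{negligible} if the inclusion of
 constant maps $V\ra\Map(K,V)$ is a weak equivalence.
\end{defn}

The second ingredient is a special case of McGibbon's theorem~\cite{mc}.
We recall a proof.

\begin{lemma}\label{le:negligible}
 The space $\OS S^n$ is negligible for $n\ge2$.
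\end{lemma}

\begin{proof}
 We use three facts.  First, the classifying space of a locally finite
 group is negligible, by Miller's theorem \cite[Theorem~A]{mi}.  Second,
 negligibility is invariant under mod $2$ homology equivalences, as one
 sees from the Postnikov tower of $V$.  Third, in a principal fibration
 of connected spaces with negligible fibre, the total space is
 negligible if and only if the base is.  This is Zabrodsky's lemma
 \cite[Section~9]{mi}.

 Let $S\langle1\rangle$ be the $0$-connected cover of the sphere
 spectrum, and put $F_n=\Omega^\infty\Sigma^nS\langle1\rangle$.  The
 Barratt--Priddy--Quillen theorem~\cite{bp} gives a homology equivalence
 $B\Sigma_\infty\ra F_0$, so $F_0$ is negligible.  As
 $\Omega F_{n+1}\simeq F_n$, the path fibrations show that every $F_n$
 is negligible.  Similarly, the mod $2$ homology equivalence
 $B\Z/2^\infty\ra K(\Z,2)$ shows that $K(\Z,n)$ is negligible for
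 $n\ge2$.  Now use the principal fibration
 $F_n\ra\OS S^n\ra K(\Z,n)$.
\end{proof}

\begin{lemma}\label{le:step}
 Let $M$ be a compact polyhedron and $g\colon M\ra V$ an essential map.
 Let $N\subset M$ be closed, and let $f\colon N\ra K$ be a map to a
 negligible countable simplicial complex.  Then there are a compact
 polyhedron $M'$ and a map $p\colon M'\ra M$ such that $gp$ is essential
 and $fp\colon p^{-1}N\ra K$ extends over $M'$.
\end{lemma}

\begin{proof}
 By the homotopy extension theorem we may change $f$ by a homotopy.  We
 may thus assume that it is the restriction of a piecewise linear map
 $f\colon N'\ra K$, where $N'$ is a closed polyhedral neighbourhood of
 $N$.  Let $R$ be the closure of $M\setminus N'$, and put
 \[ T=\operatorname{graph}(f)\cup(R\times K)\subset M\times K. \]
 The projection $p\colon T\ra M$ is a map of homotopy pushouts
 \[ N'\cup_{N'\cap R}(R\times K)\ra N'\cup_{N'\cap R}R. \]
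 As $K$ is negligible, $\Map(R,V)\ra\Map(R\times K,V)$ is a weak
 equivalence.  Hence so is $\Map(M,V)\ra\Map(T,V)$, and $gp$ is
 essential on $T$.

 Write $K$ as an increasing union of finite subcomplexes $K_r$
 containing $f(N')$.  By Lemma~\ref{le:phantom}, the map $gp$ is
 essential on $M'=T\cap(M\times K_r)$ for some $r$.  As $N$ is disjoint
 from $R$, the projection $M'\ra K$ agrees with $fp$ on $p^{-1}N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
 For each $n\ge2$, choose a countable simplicial complex $K^n$ homotopy
 equivalent to $\OS S^n$.  We construct a tower of compact polyhedra
 \[ V=M_0\leftarrow M_1\leftarrow M_2\leftarrow\dotsb \]
 in which every map $M_m\ra V$ is essential.

 A \dfn{problem} on $M_i$ consists of an integer $n\ge2$, a subcomplex
 $N$ of an iterated barycentric subdivision of $M_i$, and a homotopy
 class of maps $N\ra K^n$.  There are only countably many problems on
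 each $M_i$.  To pass from $M_m$ to $M_{m+1}$, we take a problem on some
 $M_i$ with $i\le m$, pull it back to $M_m$, and apply
 Lemmas~\ref{le:negligible} and~\ref{le:step}.  A diagonal enumeration
 ensures that every problem is eventually treated.  Put
 $Z=\varprojlim M_m$.

 Let $A\subset Z$ be closed, and let $f\colon A\ra K^n$ be a map.  The
 space $A$ is the inverse limit of its images in the $M_i$, so $f$
 factors up to homotopy through one of these images.  The resulting map
 extends to a neighbourhood of the image, and hence to a subcomplex $N$
 as above which contains the image.  That problem has been treated, so
 $f$ extends over $Z$ up to homotopy.  As $\pi_s^n(A)=[A,K^n]$, the
 hypothesis of Proposition~\ref{pr:stable} holds.  This gives all the
 assertions except that $\dim Z$ is infinite.

 The projection $Z\ra V$ is essential, because
 $[Z,V]=\varinjlim[M_m,V]$.  If $\dim Z$ were finite, Alexandroff's
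 theorem would give $\dim Z=\dim_\Z Z\le2$.  Every map from $Z$ to the
 $2$-connected complex $V$ would then be null, which is a contradiction.
\end{proof}

\begin{note}
 By the Edwards--Walsh theorem~\cite{wa}, a compactum of integral
 cohomological dimension at most $n$ is a cell-like image of a compactum
 of dimension at most $n$.  Thus a cell-like map can raise dimension
 from two to infinity and still have a weakly infinite-dimensional
 image.
\end{note}

\end{document}
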